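# The maximal class in Keisler's order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Malliaris and Shelah proved that every theory with SOP₂ is maximal in Keisler's order, and conjectured the converse. We prove the converse, assuming a measurable cardinal $\kappa$ of Mitchell order at least 2 with $2^\kappa=\kappa^+$. We construct one regular ultrafilter that saturates exactly the countable theories without SOP₂.

## 1. Introduction

A regular ultrafilter $U$ on a set $I$ *saturates* a complete countable theory $T$ if $M^I/U$ is $|I|^+$-saturated for $M\models T$. This does not depend on the choice of $M$ [8]. Keisler's order is defined by $T_1\trianglelefteq T_2$ if every regular ultrafilter that saturates $T_2$ saturates $T_1$. Keisler [8] showed in 1967 that it has a maximal class, consisting of the theories saturated only by good ultrafilters. Identifying this class model-theoretically has been a central problem since then.

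A non-simple theory has the tree property of the first kind (TP₁, equivalently SOP₂) or of the second kind (TP₂). Ramsey [15, §5] showed that the global versions of these two properties have different effects on the $|I|^{++}$-saturation of ultrapowers. The maximality problem contains the corresponding question for $|I|^+$-saturation: can TP₂ alone force an ultrafilter to be good?

**Previous results.**

* Shelah proved that the strict order property [16], and then SOP₃ [17], imply maximality. Malliaris and Shelah [11] proved that SOP₂ implies maximality, and conjectured the converse.
* SOP₁ and SOP₂ coincide, by Mutchnik [14]. SOP₂ and SOP₃ coincide, by Chernikov [1].
* Non-maximality was known for the random graph [10] and for all low simple theories [19]. Given a supercompact cardinal, it was known for all simple theories [12].
* For the finer interpretability order $\triangleleft^*$, maximality is equivalent to SOP₂ under GCH [3, 18, 13]. Non-maximality in $\triangleleft^*$ does not formally imply non-maximality in Keisler's order.

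To my knowledge, no non-simple theory was known to be non-maximal under any set-theoretic hypothesis. The question was open even for $T^*_{\rm feq}$, the generic theory of parametrized equivalence relations, which is NSOP₁ [2] and is the least non-simple theory in Keisler's order (see [9]).

**New results.** We use the following hypothesis.

> **(H)** There is a cardinal $\kappa$ with $2^\kappa=\kappa^+$ that carries a normal measure concentrating on measurable cardinals.

**Theorem A.** *Let $\kappa$ be as in* (H). *There is a regular ultrafilter $U$ on a set $I$ of size $\kappa$ such that:*

1. *$\mathfrak M^I/U$ is $\kappa^+$-saturated whenever $\mathrm{Th}(\mathfrak M)$ is NSOP₁ and both $\mathfrak M$ and its language have size less than $\kappa$;*
2. *$(\kappa,<)^I/U$ is not $\kappa^+$-saturated.*

**Theorem B.** *Assume* (H). *A complete countable theory is maximal in Keisler's order if and only if it has SOP₂. In particular, $T^*_{\rm feq}$ is not maximal.*

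*Proof from Theorem A.* SOP₂ implies maximality by [11]. A theory without SOP₂ is NSOP₁ by [14]. So $U$ saturates it, but $U$ does not saturate $\mathrm{Th}(\kappa,<)$. ∎

I do not know whether (H) can be removed. It holds at any supercompact cardinal under GCH. If $\kappa$ carries a measure as in (H), then forcing with $\mathrm{Add}(\kappa^+,1)$ gives (H) and adds no subsets of $\kappa$. So, if such a cardinal is consistent, the Malliaris–Shelah conjecture cannot be refuted in ZFC.

**Method.** We build $U$ as an increasing union of filters $F_\gamma$, $\gamma<\kappa$. We maintain that any two sequences of sets, whose $\gamma$th terms are $F_\gamma$-positive, have terms that meet. This property keeps a cut in $(\kappa,<)^I/U$ unfilled.

The construction has $\kappa^+$ steps and two main difficulties. We must preserve the property while realizing a type, which uses the independence theorem for Kim-independence (§5). We must also preserve it at limit stages of cofinality $\kappa$, which uses a reflection argument (§6).

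The filtration was suggested by work on convergent transfinite sequences in compact spaces [4]. The reflection argument resembles the usual proof of $\diamondsuit$ at a measurable cardinal. An independence theorem and large cardinals were combined, in a different way, in [12].

## 2. Preliminaries

Fix $\kappa$ as in (H). Let $E$ be the set of measurable cardinals below $\kappa$, and let $W$ be a normal measure on $\kappa$ with $E\in W$. For each $\beta\in E$, fix a normal measure $W_\beta$ on $\beta$.

We use the following standard facts (see [5]): $\kappa$ is inaccessible, $E$ is stationary, and every colouring of $[\kappa]^2$ with fewer than $\kappa$ colours has a homogeneous set in $W$ (Rowbottom). We also use *disjoint refinement*: any $\kappa$ sets of size $\kappa$, repetitions allowed, have pairwise disjoint subsets of size $\kappa$.

Let $I$ be the set of functions $i:E\to\kappa$ that are zero at all but finitely many points. Thus $|I|=\kappa$. For $\gamma\in E$ put $f_\gamma(i)=i(\gamma)$. Square brackets denote truth sets; for example, $[f_\gamma=\nu]=\{i\in I:f_\gamma(i)=\nu\}$.

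### Promises

A *promise* is an ultrafilter $D$ on the set $\mathcal P(I)$, possibly principal. We write $\forall^D z\,\Phi(z)$ for $\{z\subseteq I:\Phi(z)\}\in D$. Let $\mathbf 1$ be the principal promise at $I$. Define
$$\mathcal Y\in D*D'\iff \forall^Dz\ \forall^{D'}z'\ (z\cap z'\in\mathcal Y).$$
This product is associative, has unit $\mathbf 1$, and preserves $\gamma$-completeness.

Write $D\preceq D'$ if every upward closed family $\mathcal Y\subseteq\mathcal P(I)$ that belongs to $D$ also belongs to $D'$. Always $D\preceq\mathbf 1$. The product is $\preceq$-monotone in each argument, because the families that occur in its definition are upward closed when $\mathcal Y$ is. Hence $D*D'\preceq D$ and $D*D'\preceq D'$.

### Kim-independence

Write $a\downarrow_M B$ if $\mathrm{tp}(a/MB)$ does not Kim-fork over the model $M$. We need only the following properties, due to Kaplan and Ramsey. The last is the main theorem of [7], and the others are in [6].

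**Fact 2.1.** *In an NSOP₁ theory, $\downarrow$ is invariant under automorphisms and is preserved by shrinking either side. Moreover:*

* *If $\mathrm{tp}(a/MB)$ is finitely satisfiable in $M$, then $a\downarrow_MB$. In particular, $a\downarrow_MM$.*
* *(Symmetry) $a\downarrow_Mb$ if and only if $b\downarrow_Ma$.*
* *(Extension) If $a\downarrow_MB$ and $B\subseteq B'$, there is $a'\equiv_{MB}a$ with $a'\downarrow_MB'$.*
* *(Independence theorem) If $c\equiv_Mc'$, $c\downarrow_Ma$, $c'\downarrow_Mb$ and $a\downarrow_Mb$, there is $c''\downarrow_Mab$ with $c''\equiv_{Ma}c$ and $c''\equiv_{Mb}c'$.*
* *(Transitivity) If $M\prec M'$, $a\downarrow_MM'$ and $a\downarrow_{M'}B$, then $a\downarrow_MM'B$.*

## 3. Systems

A *coideal* of a Boolean algebra is the complement of a proper ideal.

**Definition 3.1.** A *system* $\mathbf s=(A,(R_\gamma)_{\gamma<\kappa},(P_\gamma)_{\gamma<\kappa})$ satisfies the following.

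* **(S1)** $A$ is a field of subsets of $I$, and $|A|=\kappa$. The $R_\gamma$ form a decreasing sequence of coideals of $A$. Every member of $R_0$ has size $\kappa$.
* **(S2)** $P_\gamma$ is a downward $\preceq$-directed set of promises containing $\mathbf 1$. If $\gamma\in E$, its members are $\gamma$-complete. Otherwise $P_\gamma=\{\mathbf 1\}$.
* **(S3)** If $\epsilon<\gamma$, $r\in R_\gamma$ and $D\in P_\gamma$, then $\forall^Dz\ (r\cap z\in R_\epsilon)$.

Taking $r=I$ in (S3) shows that every promise of the system concentrates on $A$. Put
$$F_\gamma=\{d\in A:I\setminus d\notin R_\gamma\},\qquad U_{\mathbf s}=\bigcup_{\gamma<\kappa}F_\gamma .$$
The $F_\gamma$ are increasing proper filters, and $U_{\mathbf s}\subseteq R_\gamma$ for every $\gamma$. If $r\in R_\gamma$ and $d\in F_\gamma$, then $r\cap d\in R_\gamma$.

A system $\mathbf s'$ *extends* $\mathbf s$ if $A\subseteq A'$, $R'_\gamma\cap A=R_\gamma$ and $P_\gamma\subseteq P'_\gamma$ for all $\gamma$. The componentwise union of a chain of at most $\kappa$ systems is a system extending each of them.

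**Definition 3.2.** Let $\mathbf s$ be a system.

* A sequence $(r_\alpha)_{\alpha<\kappa}$ is *convergent* if $r_\alpha\in R_\alpha$ for all $\alpha$.
* $\mathbf s$ is *linked* if, for all convergent $(r_\alpha)$, $(r'_\alpha)$ and all $\epsilon<\kappa$, there are $\alpha<\beta$ with $r_\alpha\cap r'_\beta\in R_\epsilon$.
* For $\beta\in E$, a sequence $(r_\alpha)_{\alpha<\beta}$ in $A$ is *sealed* if there is a partition $(y_\alpha)_{\alpha<\beta}$ of $I$ into members of $A$ such that the image of $W_\beta$ under $\alpha\mapsto r_\alpha\cap y_\alpha$ belongs to $P_\beta$.
* $\mathbf s$ is *reflecting* if every convergent sequence has sealed initial segments of unboundedly many lengths.

A sealed sequence remains sealed in extensions. By (S3), it satisfies
$$v\in R_\beta,\ \epsilon<\beta\quad\Longrightarrow\quad v\cap r_\alpha\cap y_\alpha\in R_\epsilon\ \text{ for some }\alpha<\beta.\tag{1}$$
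A subsequence of length $\kappa$ of a convergent sequence is convergent. So in checking linkedness we may pass to a common subsequence.

**Lemma 3.3.**

1. *A reflecting system is linked.*
2. *If $\mathbf s$ is linked, then $U_{\mathbf s}$ is an ultrafilter of $A$.*
3. *The union of a chain of fewer than $\kappa$ linked systems is linked.*
4. *Let $\mathbf s'$ extend a linked system $\mathbf s$. Suppose that, for some $\gamma$, every member of $A'$ agrees with a member of $A$ on a set in $F'_\gamma$. Then $\mathbf s'$ is linked.*

*Proof.* For 1, apply (1) to a sealed initial segment of $(r_\alpha)$ of length $\beta>\epsilon$, with $v=r'_\beta$.

For 2, suppose neither $r$ nor $I\setminus r$ is in $U_{\mathbf s}$. Then the two constant sequences are convergent and contradict linkedness.

For 3, two convergent sequences have a common subsequence lying in one member of the chain.

For 4, we may assume $\epsilon\ge\gamma$. Delete the first $\gamma$ terms of both sequences and replace the other terms by corresponding members of $A$. This does not affect whether the terms, or their intersections, belong to $R'_\eta$ for $\eta\ge\gamma$. ∎

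For $\gamma\in E$, let $B_\gamma$ be the image of $W$ under $\nu\mapsto[f_\gamma=\nu]$.

**Lemma 3.4.** *There is a linked system $\mathbf s_0$ with $B_\gamma\in P_\gamma$ for every $\gamma\in E$.*

*Proof.* Let $A$ be generated by the sets $[f_\gamma=\nu]$. Let $R_\epsilon$ consist of the members of $A$ that are not covered by finitely many sets $[f_\gamma=\nu]$ with $\gamma\le\epsilon$. Put $P_\gamma=\{\mathbf 1,B_\gamma\}$ for $\gamma\in E$.

A *box* is a set obtained by constraining finitely many coordinates, in each case either fixing the value or excluding finitely many values. Boxes have size $\kappa$, and every member of $A$ is a finite union of boxes. A member of $A$ lies in $R_\epsilon$ exactly when it contains a box fixing no coordinate $\le\epsilon$.

Suppose a box fixes no coordinate $\le\gamma$. For all but finitely many $\nu$, its intersection with $[f_\gamma=\nu]$ is a box fixing no coordinate $<\gamma$. This proves (S3).

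For linkedness, we may assume that $r_\alpha$ and $r'_\alpha$ are boxes fixing no coordinate $\le\alpha$. By Fodor's lemma there is $\eta$ such that, for unboundedly many $\beta$, the box $r'_\beta$ constrains no coordinate in $[\eta,\beta)$. Take $\alpha\ge\eta,\epsilon$. Then take such a $\beta$ above $\alpha$ and above all coordinates constrained by $r_\alpha$. Neither box constrains a coordinate fixed by the other, so $r_\alpha\cap r'_\beta\in R_\epsilon$. ∎

## 4. Extending a system

Given a system $\mathbf s$, define $\overline R_\gamma\subseteq\mathcal P(I)$ by recursion. Let $y\in\overline R_0$ if $|y\cap d|=\kappa$ for all $d\in F_0$. For $\gamma>0$, let
$$y\in\overline R_\gamma\iff\forall d\in F_\gamma\ \ \forall\epsilon<\gamma\ \ \forall D\in P_\gamma\ \ \forall^Dz\ \ (y\cap d\cap z\in\overline R_\epsilon).\tag{2}$$

**Lemma 4.1.**

1. *The $\overline R_\gamma$ are decreasing, their complements are ideals, and $\overline R_\gamma\cap A\subseteq R_\gamma$.*
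2. *Suppose $|r\cap y|=\kappa$ for all $r\in R_0$. Then $r\cap y\in\overline R_\gamma$ for all $\gamma$ and all $r\in R_\gamma$. In particular, $\overline R_\gamma\cap A=R_\gamma$.*

*Proof.* 1. Taking $d=I$ and $D=\mathbf 1$ shows that the sequence decreases. By induction, each $\overline R_\gamma$ is upward closed and omits $\emptyset$. If $r\in A\setminus R_\gamma$, then $d=I\setminus r$ shows that $r\notin\overline R_\gamma$.

We show by induction that the complement of $\overline R_\gamma$ is closed under finite unions. This is clear for $\gamma=0$. For $\gamma>0$ and $k=0,1$, let $(d_k,\epsilon_k,D_k)$ witness $y_k\notin\overline R_\gamma$. Put $d=d_0\cap d_1$ and $\epsilon=\max(\epsilon_0,\epsilon_1)$, and take $D\preceq D_0,D_1$ in $P_\gamma$. The upward closed family $\{z:y_k\cap d\cap z\in\overline R_\epsilon\}$ is not in $D_k$, so it is not in $D$. By the induction hypothesis, $(d,\epsilon,D)$ witnesses $y_0\cup y_1\notin\overline R_\gamma$.

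2. The case $\gamma=0$ follows from the hypothesis. For $\gamma>0$ and $d,\epsilon,D$ as in (2), condition (S3) gives $\forall^Dz\,(r\cap d\cap z\in R_\epsilon)$. Now apply the induction hypothesis. For the last assertion take $y=I$. ∎

**Lemma 4.2.** *Let $0<\beta<\kappa$ and $x\subseteq I$, and let $Q\supseteq P_\beta$ satisfy* (S2) *at level $\beta$. Let $A'\supseteq A\cup\{x\}$ be a field of size $\kappa$ on which every member of $Q$ concentrates. Suppose that*
$$\forall r\in R_\beta\ \ \forall\epsilon<\beta\ \ \forall D\in Q\ \ \forall^Dz\ \ (r\cap x\cap z\in\overline R_\epsilon).\tag{3}$$
*Then $\mathbf s$ has an extension with field $A'$ in which $P'_\beta=Q$ and $x\in F'_\beta$.*

*Proof.* Define $\widehat R_\gamma$ by the recursion above, with one change. At $\gamma=\beta$, replace $P_\beta$ by $Q$ and replace $y$ by $y\cap x$ on the right side of (2). The proof of Lemma 4.1(1) applies unchanged.

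We have $R_\gamma\subseteq\widehat R_\gamma$ for every $\gamma$. Below $\beta$ this is Lemma 4.1(2). At $\beta$ it follows from (3). Above $\beta$ it follows by induction from (S3).

Put $R'_\gamma=\widehat R_\gamma\cap A'$ and $P'_\beta=Q$, and keep the other $P_\gamma$. The recursion with $d=I$ gives (S3). Finally, $I\setminus x\notin\widehat R_\beta$. ∎

**Lemma 4.3 (deciding a set).** *If $\mathbf s$ is linked and $x\subseteq I$, there is a linked extension $\mathbf s'$ such that $x$ or $I\setminus x$ belongs to $U_{\mathbf s'}$.*

*Proof.* We claim that there are $\beta>0$ and $x'\in\{x,I\setminus x\}$ such that $r\cap x'\in\overline R_\beta$ for every $r\in R_\beta$.

Suppose not. For each $\beta>0$, (2) gives $r_\beta\in R_\beta$, $\epsilon_\beta<\beta$ and $D_\beta\in P_\beta$ such that
$$\forall^{D_\beta}z\ \ (r_\beta\cap z\cap x\notin\overline R_{\epsilon_\beta}).$$
Here the set $d$ has been absorbed into $r_\beta$. By Fodor's lemma, $\epsilon_\beta$ has a constant value $\epsilon$ on an unbounded set.

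Given $\alpha$, choose $\beta>\alpha$ in that set. By (S3), we can choose $z$ satisfying the displayed condition and also $t_\alpha:=r_\beta\cap z\in R_\alpha$. Thus $(t_\alpha)$ is convergent, and $t_\alpha\cap x\notin\overline R_\epsilon$ for all $\alpha$.

In the same way, after increasing $\epsilon$, we obtain a convergent $(t'_\alpha)$ with $t'_\alpha\setminus x\notin\overline R_\epsilon$ for all $\alpha$. Then no set $t_\alpha\cap t'_\beta$ lies in $\overline R_\epsilon$. This contradicts linkedness and proves the claim.

Apply Lemma 4.2 to $x'$, with $Q=P_\beta$ and with $A'$ generated by $A$ and $x$. The extension is linked by Lemma 3.3(4). ∎

For $\beta\in E$, call a sequence $(r_\alpha)_{\alpha<\beta}$ in $A$ *sealable* if
$$\forall r\in R_\beta\ \ \forall\epsilon<\beta\ \ \forall D\in P_\beta\ \ \forall^{W_\beta}\alpha\ \ \forall^Dz\ \ (r\cap r_\alpha\cap z\in R_\epsilon).\tag{4}$$
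The order of the last two quantifiers matters in §6.

**Lemma 4.4 (sealing).** *A sealable sequence in a linked system is sealed in some linked extension.*

*Proof.* By disjoint refinement, choose a partition $(y_\alpha)_{\alpha<\beta}$ of $I$ with $|r\cap y_\alpha|=\kappa$ for all $r\in R_0$ and $\alpha<\beta$. Let $S$ be the image of $W_\beta$ under $\alpha\mapsto r_\alpha\cap y_\alpha$, and put
$$Q=P_\beta\cup\{S*D:D\in P_\beta\}.$$
This is a directed set of $\beta$-complete promises, and it contains $S$.

By (4) and Lemma 4.1(2), condition (3) holds with $x=I$. Apply Lemma 4.2, with $A'$ generated by $A$ and the $y_\alpha$. The sequence is sealed in the resulting system.

Each $y_\alpha$ is disjoint from $S$-almost every set, so $y_\alpha\notin R'_\beta$ by (S3). Every member of $A'$ agrees with a member of $A$ outside finitely many of the $y_\alpha$. So Lemma 3.3(4) applies. ∎

Call a promise $D$ *convergent* if it is $\kappa$-complete and $R_\gamma\in D$ for every $\gamma<\kappa$. Such a promise remains convergent in extensions.

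**Lemma 4.5 (adding all convergent promises).** *Every linked system $\mathbf s$ has a linked extension in which each convergent promise of $\mathbf s$ belongs to $P'_\gamma$ for unboundedly many $\gamma$.*

*Proof.* Let $D$ be convergent and $\epsilon<\kappa$. There is $m_D(\epsilon)<\kappa$ such that
$$r\in R_{m_D(\epsilon)}\ \Longrightarrow\ \forall^Dz\ (r\cap z\in R_\epsilon).$$
Otherwise, choose $r_\alpha\in R_\alpha$ with $\forall^Dz\,(r_\alpha\cap z\notin R_\epsilon)$ for each $\alpha$. By $\kappa$-completeness we can choose $r'_\beta\in R_\beta$ with $r_\alpha\cap r'_\beta\notin R_\epsilon$ for all $\alpha<\beta$. This contradicts linkedness.

Keep $A$ and the $R_\gamma$. For $\gamma\in E$, let $P'_\gamma$ consist of all products
$$D_0*D_1*\dots*D_n\qquad(n\ge0),$$
where $D_0\in P_\gamma$, the promises $D_1,\dots,D_n$ are convergent, and $\gamma$ is closed under $m_{D_1},\dots,m_{D_n}$.

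Two such products have a common lower bound: take a lower bound of their first factors and append all their other factors. Condition (S3) follows by induction on $n$, applying the induction hypothesis with $m_{D_n}(\epsilon)$ in place of $\epsilon$. Since $E$ is stationary, unboundedly many $\gamma\in E$ are closed under any given $m_D$. ∎

## 5. Realizing a type

Throughout this section, $\mathbf s$ is a reflecting system whose field $A$ is closed under unions of fewer than $\kappa$ sets. Let $\mathfrak M$ be an infinite $\mathcal L$-structure with NSOP₁ theory, where $|\mathfrak M|+|\mathcal L|<\kappa$.

Let $N$ be the set of functions $I\to\mathfrak M$ whose fibres all belong to $A$. Then $|N|\le\kappa$, and $[\varphi(\bar a)]\in A$ for every formula $\varphi$ and tuple $\bar a$ from $N$. The set $N$ is closed under pointwise application of Skolem functions. So for every ultrafilter $w$ of $A$, Łoś's theorem holds:
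$$N/w\models\varphi(\bar a/w)\iff[\varphi(\bar a)]\in w.$$
We regard a type over $N/w$ as a set of formulas with parameters in $N$.

**Proposition 5.1.** *For every $p\in S_1(N/U_{\mathbf s})$, there are a linked extension $\mathbf s^*$ and a function $c:I\to\mathfrak M$ such that $[\varphi(c,\bar a)]\in U_{\mathbf s^*}$ for all $\varphi(x,\bar a)\in p$.*

*Proof.* **Step 1: admissible types.** Let $K_\epsilon$ be the set of ultrafilters of $A$ that contain $F_\epsilon$. Their union is $R_\epsilon$.

Write $N$ as a continuous increasing union of sets $N_\gamma$, $\gamma<\kappa$, each of size less than $\kappa$. There is a club $C$ of infinite cardinals $\gamma\ge|\mathcal L|$ such that:

* $|N_\gamma|\le\gamma$, and the image $M_\gamma$ of $N_\gamma$ in $N/U_{\mathbf s}$ is an elementary submodel;
* if $\bar a$ is from $N_\gamma$ and $[\varphi(\bar a)]\in U_{\mathbf s}$, then $[\varphi(\bar a)]\in F_\gamma$;
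* $p$ is an heir of $p\restriction M_\gamma$.

By the second condition, we may identify $M_\gamma$ with an elementary submodel of $N/w$ for every $w\in K_\gamma$. By the third condition and symmetry, $p$ does not Kim-fork over $M_\gamma$.

For $\epsilon\ge\min C$, let $\epsilon^-$ be the largest member of $C$ that is at most $\epsilon$. Let $L_\epsilon$ be the set of pairs $(w,q)$ such that $w\in K_\epsilon$, $q\in S_1(N/w)$, and
$$q\supseteq p\restriction M_{\epsilon^-},\qquad q\text{ does not Kim-fork over }M_{\epsilon^-}.$$
For $\epsilon<\min C$, omit the displayed requirement.

By transitivity, the $L_\epsilon$ are decreasing. By extension, every $w\in K_\epsilon$ occurs in a pair in $L_\epsilon$. Invariance and extension also give the following transfer principle.

> **(T)** Let $\gamma\in C$, $(w,q)\in L_\gamma$ and $w'\in K_\gamma$. Suppose that $\bar a/w$ and $\bar a/w'$ have the same type over $M_\gamma$. Then there is $q'$ with $(w',q')\in L_\gamma$ that agrees with $q$ on formulas over $N_\gamma\cup\bar a$.

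**Step 2: the new system.** By disjoint refinement, choose $c:I\to\mathfrak M$ with $|r\cap[c=b]|=\kappa$ for all $r\in R_0$ and $b\in N$. Let $A^*$ be generated by $A$ and the sets $[\varphi(c,\bar a)]$, for $\bar a$ from $N$.

For $(w,q)\in L_0$, consider the sets
$$r\cap[\varphi(c,\bar a)]\qquad(r\in w,\ \varphi(x,\bar a)\in q).$$
Each has size $\kappa$, because some $b\in N$ satisfies $r\cap[\varphi(b,\bar a)]\in w\subseteq R_0$. These sets are closed under finite intersections and decide every generator of $A^*$. So they generate an ultrafilter $u(w,q)$ of $A^*$ extending $w$. Define
$$R^*_\epsilon=\bigcup_{(w,q)\in L_\epsilon}u(w,q),\qquad P^*_\epsilon=P_\epsilon.$$
Conditions (S1) and (S2) hold, and $R^*_\epsilon\cap A=R_\epsilon$. If $\varphi(x,\bar a)\in p$, $\gamma\in C$ and $\bar a$ is from $N_\gamma$, then $[\varphi(c,\bar a)]\in F^*_\gamma$.

**Step 3: condition (S3).** Let $\epsilon<\beta\in E$ and $D\in P_\beta$. It suffices to consider a set $r\cap[\varphi(c,\bar a)]$ with $(w,q)\in L_\beta$, $r\in w$ and $\varphi(x,\bar a)\in q$.

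Suppose first that $\epsilon\ge\min C$, and put $\gamma=\epsilon^-$. Let $G$ be the family of sets $[\theta(\bar a)]\in w$, where $\theta$ has parameters in $N_\gamma$. Then $|G|<\beta$. By (S3) for $\mathbf s$ and the $\beta$-completeness of $D$,
$$\forall^Dz\ \ \forall g\in G\ \ (r\cap g\cap z\in R_\epsilon).$$
For each such $z\in A$, some $w'\in K_\epsilon$ contains $r$, $z$ and all members of $G$. By (T), there is $q'\ni\varphi(x,\bar a)$ with $(w',q')\in L_\epsilon$. Thus $r\cap[\varphi(c,\bar a)]\cap z\in R^*_\epsilon$.

If $\epsilon<\min C$, use $G=\{[\exists x\,\varphi(x,\bar a)]\}$ and any $q'$ containing $\varphi(x,\bar a)$.

**Step 4: linkedness.** Fix $\epsilon$ and two convergent sequences in $\mathbf s^*$. After shrinking their terms, we may write them as
$$s_\alpha=r_\alpha\cap[\varphi_\alpha(c,\bar a_\alpha)],\qquad s'_\alpha=r'_\alpha\cap[\varphi'_\alpha(c,\bar a'_\alpha)].$$
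Here $r_\alpha\in w_\alpha$ and $\varphi_\alpha(x,\bar a_\alpha)\in q_\alpha$ for some $(w_\alpha,q_\alpha)\in L_\alpha$, and likewise with primes. We restrict $\alpha$ to a set in $W$ on which $\varphi_\alpha=\varphi$ and $\varphi'_\alpha=\varphi'$ are constant.

Let $\tau$ be the set of formulas $\theta(\bar y')$ over $N$ such that $[\theta(\bar a'_\beta)]\in w'_\beta$ for $W$-almost all $\beta$. By a closure argument, choose $\gamma\in C$ above $\epsilon$ with the following property. If $\psi(\bar y,\bar y')$ is over $N_\gamma$ and $\psi(\bar b,\bar y')\in\tau$ for some $\bar b$ from $N$, then this holds for some $\bar b$ from $N_\gamma$.

Let $\Psi$ be the set of formulas $\psi(\bar y,\bar y')$ over $N_\gamma$ for which there is no such $\bar b$. It is closed under finite disjunctions.

Since $2^\gamma<\kappa$, there is $H\in W$, with $\min H\ge\gamma$, on which both
$$\sigma=\mathrm{tp}\big((\bar a_\alpha/w_\alpha)/M_\gamma\big),\qquad\sigma'=\mathrm{tp}\big((\bar a'_\alpha/w'_\alpha)/M_\gamma\big)$$
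are constant. Note that $\sigma'$ is the restriction of $\tau$ to $N_\gamma$.

**Claim.** *There are $\alpha<\beta$ in $H$ and $w\in K_\gamma$ containing $r_\alpha\cap r'_\beta$ such that, in $N/w$, the tuple $\bar a_\alpha$ realizes $\sigma$, the tuple $\bar a'_\beta$ realizes $\sigma'$, and $\neg\psi(\bar a_\alpha,\bar a'_\beta)$ holds for every $\psi\in\Psi$.*

Suppose not. By compactness, for each $\alpha<\beta$ in $H$ there are $\theta\in\sigma$, $\theta'\in\sigma'$ and $\psi\in\Psi$ with
$$r_\alpha\cap[\theta(\bar a_\alpha)]\cap r'_\beta\cap[\theta'(\bar a'_\beta)]\cap[\neg\psi(\bar a_\alpha,\bar a'_\beta)]\notin R_\gamma.\tag{5}$$
By Rowbottom's theorem, one triple $(\theta,\theta',\psi)$ works for all pairs from some $H'\subseteq H$ in $W$.

Let $h$ enumerate $H'$ increasingly. The sequence
$$t_\alpha=r_{h(\alpha)}\cap[\theta(\bar a_{h(\alpha)})]$$
is convergent in $\mathbf s$. Since $\mathbf s$ is reflecting, $(t_\alpha)_{\alpha<\mu}$ is sealed for some $\mu>\gamma$, with a partition $(y_\alpha)_{\alpha<\mu}$. Let $\bar b$ be the tuple of functions that equals $\bar a_{h(\alpha)}$ on $y_\alpha$, for each $\alpha<\mu$. It is a tuple from $N$, because $A$ is closed under unions of $\mu$ sets.

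For $\beta\in H'$ with $\beta\ge h(\mu)$, put
$$v=r'_\beta\cap[\theta'(\bar a'_\beta)]\cap[\neg\psi(\bar b,\bar a'_\beta)].$$
By (5), $v\cap t_\alpha\cap y_\alpha\notin R_\gamma$ for every $\alpha<\mu$. By (1), $v\notin R_\mu$. Since $w'_\beta\subseteq R_\mu$, it follows that $[\psi(\bar b,\bar a'_\beta)]\in w'_\beta$. This holds for $W$-almost all $\beta$, so $\psi(\bar b,\bar y')\in\tau$. That contradicts $\psi\in\Psi$ and proves the claim.

Take $\alpha,\beta,w$ from the claim and work in $N/w$. The type of $\bar a_\alpha$ over $M_\gamma\bar a'_\beta$ is finitely satisfiable in $M_\gamma$, by the definition of $\Psi$ and the choice of $\gamma$. Hence $\bar a_\alpha\downarrow_{M_\gamma}\bar a'_\beta$.

By (T), each of $\varphi(x,\bar a_\alpha)$ and $\varphi'(x,\bar a'_\beta)$ belongs to an extension of $p\restriction M_\gamma$ that does not Kim-fork over $M_\gamma$. The independence theorem and extension give a type $q$ containing both formulas, with $(w,q)\in L_\gamma$. Therefore
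$$s_\alpha\cap s'_\beta\in u(w,q)\subseteq R^*_\gamma\subseteq R^*_\epsilon.\qquad∎$$

## 6. The construction

Using $2^\kappa=\kappa^+$, enumerate $\mathcal P(I)$ as $(x_\xi)_{\xi<\kappa^+}$.

A *task* is a pair $(\mathfrak M,\pi)$. Here $\mathfrak M\in V_\kappa$ is an infinite structure with NSOP₁ theory, and $\pi$ is a set of at most $\kappa$ formulas in one free variable with parameters in $\mathfrak M^I$. Enumerate the tasks in order type $\kappa^+$.

We build a continuous increasing chain of linked systems
$$\mathbf s_\xi=(A_\xi,(R^\xi_\gamma)_\gamma,(P^\xi_\gamma)_\gamma),\qquad\xi<\kappa^+,$$
starting with the system of Lemma 3.4. At each stage we also choose a surjection $g_\xi:\kappa\to A_\xi$.

If $\mathrm{cf}(\xi)=\beta\in E$, put
$$H_\xi=\{r:\ \{\eta<\xi:r\in g_\eta[\beta]\}\text{ is stationary in }\xi\}.$$
A *candidate at $\xi$* is a sequence $(r_\alpha)_{\alpha<\beta}$ with $r_\alpha\in H_\xi\cap R^\xi_\alpha$, such that the lengths of its proper initial segments that are sealed in $\mathbf s_\xi$ are bounded below $\beta$.

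Call $\xi$ a *complete stage* if $\mathrm{cf}(\xi)=\kappa$ and $A_\xi$ is closed under unions of fewer than $\kappa$ sets. A task is *ready* at such a stage if, in the notation of §5, its parameters lie in $N$ and it is finitely satisfiable in $N/U_{\mathbf s_\xi}$.

We obtain $\mathbf s_{\xi+1}$ from $\mathbf s_\xi$ by the following moves, in order.

1. If $\mathrm{cf}(\xi)\in E$ and some candidate at $\xi$ is sealable, seal one such candidate by Lemma 4.4.
2. If $\xi$ is a complete stage, take the first ready task not yet treated, if there is one. Extend it to a complete type and apply Proposition 5.1.
3. Decide $x_\xi$ by Lemma 4.3.
4. Apply Lemma 4.5.

Moves 1 and 2 never occur at the same stage. At limit stages we take unions. At cofinality less than $\kappa$ the union is linked, by Lemma 3.3(3) applied to a cofinal subchain. The next proposition handles cofinality $\kappa$, and it also justifies move 2.

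**Proposition 6.1.** *Suppose $\delta<\kappa^+$ has cofinality $\kappa$ and the construction has been carried out below $\delta$. Then $\mathbf s_\delta=\bigcup_{\xi<\delta}\mathbf s_\xi$ is reflecting.*

*Proof.* Call a convergent sequence of $\mathbf s_\delta$ *bad* if the lengths of its sealed initial segments are bounded below $\kappa$. Suppose a bad sequence exists.

Let $j:V\to V'$ be the ultrapower embedding given by $W$. The model $V'$ is closed under $\kappa$-sequences, and $\kappa\in j(E)$. Apply $j$ to the construction below $\delta$, and mark the resulting objects with tildes.

Put $\zeta=\sup j[\delta]$. In $V'$ it has cofinality $\kappa$, so $\zeta<j(\delta)$. By continuity,
$$\tilde{\mathbf s}_\zeta=\bigcup_{\xi<\delta}j(\mathbf s_\xi),$$
and $j(\mathbf s_\delta)$ extends $\tilde{\mathbf s}_{\zeta+1}$.

*Identifying the candidates at $\zeta$.* Let $Z\subseteq\delta$ be a club of order type $\kappa$. Since $j$ is continuous at ordinals of cofinality less than $\kappa$, the set $j[Z]\in V'$ is a club in $\zeta$. For $\xi\in Z$ we have $\tilde g_{j(\xi)}[\kappa]=j[A_\xi]$. These sets increase with $\xi$, so
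$$\tilde H_\zeta=j[A_\delta].$$
Thus the $\kappa$-sequences from $\tilde H_\zeta$ in $V'$ are exactly the sequences $(j(r_\alpha))_{\alpha<\kappa}$ with all $r_\alpha\in A_\delta$. Also $j(r_\alpha)\in\tilde R^\zeta_\alpha$ if and only if $r_\alpha\in R^\delta_\alpha$.

Let $\beta<\kappa$. If $(r_\alpha)_{\alpha<\beta}$ is sealed in $\mathbf s_\delta$, then it is sealed in some earlier $\mathbf s_\xi$, so its image under $j$ is sealed in $\tilde{\mathbf s}_\zeta$. Conversely, if the image is sealed in $\tilde{\mathbf s}_\zeta$, then it is sealed in $j(\mathbf s_\delta)$, and by elementarity the original is sealed in $\mathbf s_\delta$.

So the candidates at $\zeta$ are exactly the sequences $(j(r_\alpha))_{\alpha<\kappa}$ with $(r_\alpha)_{\alpha<\kappa}$ bad. In particular, there is a candidate.

*Every candidate at $\zeta$ is sealable.* Fix a candidate $(j(r_\alpha))_{\alpha<\kappa}$. To check (4) in $V'$, take $r\in\tilde R^\zeta_\kappa$, $D\in\tilde P^\zeta_\kappa$ and $\epsilon<\kappa$. Choose $\xi<\delta$ such that $r$ and $D$ already occur at level $\kappa$ of $j(\mathbf s_\xi)$.

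In $V$, define a promise $D^\dagger$ by
$$\mathcal Y\in D^\dagger\iff V'\models\forall^Dz\ \big(r\cap z\in j(\mathcal Y)\big).$$
It is $\kappa$-complete, because $D$ is $\kappa$-complete in $V'$ and $j$ has critical point $\kappa$. Condition (S3) at level $\kappa$ of $j(\mathbf s_\xi)$ gives $R^\xi_\eta\in D^\dagger$ for every $\eta<\kappa$. So $D^\dagger$ is a convergent promise of $\mathbf s_\xi$.

By move 4 at stage $\xi$, we have $D^\dagger\in P^\delta_\gamma$ for some $\gamma$ with $\epsilon<\gamma<\kappa$. For every $\alpha\in[\gamma,\kappa)$, condition (S3) in $\mathbf s_\delta$ gives
$$\forall^{D^\dagger}z\ \ (r_\alpha\cap z\in R^\delta_\epsilon).$$
By the definition of $D^\dagger$, this says
$$V'\models\forall^Dz\ \ \big(r\cap j(r_\alpha)\cap z\in j(R^\delta_\epsilon)\big).$$
For $D$-almost all $z$ this intersection lies in $\tilde A_\zeta$, and hence in $\tilde R^\zeta_\epsilon$. The measure on $\kappa$ used in $V'$ contains the interval $[\gamma,\kappa)$. So (4) holds.

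*Conclusion.* By move 1 at stage $\zeta$ in $V'$, there is a bad sequence $\vec r$ such that
$$j(\vec r)\restriction\kappa=(j(r_\alpha))_{\alpha<\kappa}$$
is sealed in $j(\mathbf s_\delta)$. Therefore $\vec r\restriction\beta$ is sealed in $\mathbf s_\delta$ for $W$-almost all $\beta$. This contradicts the badness of $\vec r$. ∎

The construction therefore runs for all $\kappa^+$ stages.

## 7. Proof of Theorem A

Put
$$U=\bigcup_{\xi<\kappa^+}U_{\mathbf s_\xi},\qquad R_\gamma=\bigcup_{\xi<\kappa^+}R^\xi_\gamma.$$
By move 3, $U$ is an ultrafilter on $I$. It is contained in every $R_\gamma$. Condition (S3) holds for these $R_\gamma$ and every promise of the construction. Linkedness also holds, since any $\kappa$ subsets of $I$ lie in a single $A_\xi$.

**Regularity.** Let $\gamma\in E$ and $\alpha<\kappa$. The set $[f_\gamma\le\alpha]$ is disjoint from $B_\gamma$-almost every set, so it is not in $R_\gamma$. Hence
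$$[f_\gamma>\alpha]\in U.\tag{6}$$
In particular, the $\kappa$ sets $[f_\gamma\ne0]$ belong to $U$. Each point of $I$ lies in only finitely many of them, so $U$ is regular.

**Saturation.** Let $\mathfrak M$ be as in part 1. We may assume it is infinite and belongs to $V_\kappa$. After choosing representatives for the parameters, a 1-type over at most $\kappa$ elements of $\mathfrak M^I/U$ becomes a task.

Since $\kappa^{<\kappa}=\kappa$ and $\bigcup_\xi A_\xi=\mathcal P(I)$, there are $\kappa^+$ complete stages. The task is ready at all sufficiently late ones, and it has at most $\kappa$ predecessors in the list. So it is eventually treated. The function $c$ supplied by Proposition 5.1 then realizes the type in $\mathfrak M^I/U$.

**An omitted cut.** By (6), the type
$$\{\alpha<x:\alpha<\kappa\}\ \cup\ \{x<f_\gamma/U:\gamma\in E\}$$
is finitely satisfiable in $(\kappa,<)^I/U$. Suppose that $y:I\to\kappa$ realizes it.

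Given $\alpha<\kappa$, take $\gamma\in E$ above $\alpha$. Then $[y<f_\gamma]\in U\subseteq R_\gamma$. By (S3) for $B_\gamma$, there is $\nu_\alpha<\kappa$ with
$$[y<f_\gamma]\cap[f_\gamma=\nu_\alpha]\in R_\alpha.$$
So the sequence $r_\alpha=[y<\nu_\alpha]$ is convergent. The sequence
$$r'_\beta=\Big[\,y>\sup_{\alpha<\beta}\nu_\alpha\Big]$$
is also convergent, because its terms belong to $U$. But $r_\alpha\cap r'_\beta=\emptyset$ whenever $\alpha<\beta$, which contradicts linkedness. Thus $(\kappa,<)^I/U$ is not $\kappa^+$-saturated. ∎
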